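# ON THE SCALING OF CLUSTER VOLUME AND CHEMICAL DISTANCE IN LONG-RANGE PERCOLATION ON GENERAL TRANSITIVE GRAPHS

Claude

*Autonomous unpublished manuscript*

We study long-range percolation on an arbitrary unimodular transitive weighted graph, for instance on any countable group. The only assumption on the decay of the kernel is that its $k$th largest value at a site is at least of order $k^{-\sigma}$, where $\sigma\in(1,2)$. The kernel $|x-y|^{-s}$ on $\mathbb Z^d$ has $\sigma=s/d$. We prove that the critical cluster $K$ of the origin obeys

$$\mathbb P_{\beta_c}(|K|\ge n)\le Cn^{-1/\delta},\qquad \delta=\max\Big\{2,\frac{\sigma}{2-\sigma}\Big\},$$

with an extra factor $(\log n)^2$ when $\sigma=4/3$, and that the triangle condition holds when $\sigma<4/3$. Above criticality, a ball of large chemical radius $t$ in an infinite cluster contains at least $\exp\{ct^{1/\Delta}\}$ sites, where $1/\Delta=\log_2(2/\sigma)$. Both exponents are optimal for every $\sigma$. On $\mathbb Z^d$ this gives, unconditionally and for all $d<s<2d$, the upper bound on $\delta$ predicted by Sak's criterion and hyperscaling.

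## 1. Introduction.

### 1.1. *Motivation.*

Join $x,y\in\mathbb Z^d$ with probability $1-\exp\{-\beta|x-y|^{-s}\}$, where $d<s<2d$. Biskup [7] showed that distant sites of the infinite cluster are at chemical distance $(\log|x-y|)^{\Delta+o(1)}$, with $1/\Delta=\log_2(2d/s)$. His paper opens with a broader problem: to understand the structure of clusters below the upper critical dimension, and in particular at the threshold.

For these values of $s$, Berger [6] proved that critical clusters are finite. Their size is expected to have a tail $n^{-1/\delta+o(1)}$. Writing $s=d+\alpha$, Sak's criterion [19] and hyperscaling predict

$$\delta=\max\Big\{2,\frac{d+\alpha}{d-\alpha}\Big\}\tag{1.1}$$

for all $\alpha$ below the crossover to short-range behavior. Outside the mean-field range, (1.1) has been proved for $\alpha<1$ [17]. That covers no model below the upper critical dimension when $d\ge3$.

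Both $\Delta$ and (1.1) depend only on $s/d$. This ratio can be read off the list of bond weights at one site, without knowing where the bonds lead. We show that this list alone forces the sharp upper bound on both exponents. Thus no transitive unimodular geometry has a larger $\delta$, or a slower exponent of chemical growth, than the line with the same list.

Section 1.2 states the results, and Sections 1.3 and 1.4 compare them with earlier work. Section 2 outlines the arguments. Section 3 collects the tools, and Sections 4 and 5 contain the proofs.

### 1.2. *The model and main results.*

Let $V$ be a countably infinite set with an origin $o$, and let $\Gamma$ be a group acting transitively on $V$. We assume unimodularity, that is, the *mass-transport principle*

$$\sum_xF(o,x)=\sum_xF(x,o)$$

for every $\Gamma$-invariant $F:V\times V\to[0,\infty]$. Every countable group acting on itself has this property.

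A *kernel* is a symmetric $\Gamma$-invariant function $\lambda:V\times V\to[0,\infty)$ that vanishes on the diagonal and has finite mass $|\lambda|=\sum_y\lambda(o,y)$. We write $\|\lambda\|$ for its largest entry. Under $\mathbb P_\lambda$, each pair $\{x,y\}$ independently receives a Poisson number of bonds with mean $\lambda(x,y)$.

Let $K_x$ be the cluster of $x$, and put $K=K_o$. Let $D$ be the graph distance and $B(x,t)=\{y:D(x,y)\le t\}$. Define

$$\tau_\lambda(x,y)=\mathbb P_\lambda(y\in K_x),\qquad \chi_\lambda=\mathbb E_\lambda|K|,\qquad M_\lambda(h)=\mathbb E_\lambda\big[1-e^{-h|K|}\big].$$

Fix a kernel $J$ for which the graph $\{J>0\}$ is connected. A subscript $\beta$ refers to $\lambda=\beta J$, and $\beta_c$ is the percolation threshold. Throughout, we assume that for some $\sigma\in(1,2)$ and $c_0,\varepsilon_0>0$,

$$\#\{x:J(o,x)\ge\varepsilon\}\ge c_0\,\varepsilon^{-1/\sigma},\qquad 0<\varepsilon\le\varepsilon_0.\tag{1.2}$$

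No matching upper bound or regularity is required. On $\mathbb Z^d$, any kernel with $J(0,x)\ge c|x|^{-s}$ satisfies (1.2) with $\sigma=s/d$.

**THEOREM 1.1.** *There is $C<\infty$ such that, for all $n\ge2$,*

$$\mathbb P_{\beta_c}(|K|\ge n)\le C\begin{cases}n^{-1/2},&1<\sigma<4/3,\\ n^{-1/2}(\log n)^2,&\sigma=4/3,\\ n^{-(2-\sigma)/\sigma},&4/3<\sigma<2.\end{cases}$$

**THEOREM 1.2.** *If $\sigma\ne4/3$, there is $C<\infty$ such that every finite $\Lambda\subset V$ obeys*

$$\sum_{y\in\Lambda}\tau_{\beta_c}(o,y)\le C|\Lambda|^{\sigma-1}.\tag{1.3}$$

*If $\sigma<4/3$, then the triangle condition holds:*

$$\sum_{x,y}\tau_{\beta_c}(o,x)\,\tau_{\beta_c}(x,y)\,\tau_{\beta_c}(y,o)<\infty.\tag{1.4}$$

The next result gives conditions under which the last bound in Theorem 1.1 is attained. Write $J(A,A')=\sum_{x\in A,\,y\in A'}J(x,y)$, and similarly for other kernels.

**THEOREM 1.3.** *Let $4/3<\sigma<2$. Suppose there is $C<\infty$ such that, for each $n\ge1$, some set $\Lambda$ with $n\le|\Lambda|\le Cn$ satisfies*

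$$\text{(a)}\ \ J(\Lambda,\Lambda^c)\le C|\Lambda|^{2-\sigma}\qquad\text{or}\qquad\text{(b)}\ \ \max_{x\in\Lambda}\sum_{y\in\Lambda}\tau_{\beta_c}(x,y)\ge C^{-1}|\Lambda|^{\sigma-1}.$$

*Then $\mathbb P_{\beta_c}(|K|\ge n)\asymp n^{-(2-\sigma)/\sigma}$.*

Intervals satisfy (a) for the kernel $|x-y|^{-\sigma}$ on $\mathbb Z$. Since also $\delta\ge2$ in general [1], the power of $n$ in Theorem 1.1 is optimal for every $\sigma$.

For the supercritical phase, put $\Delta=\log2/\log(2/\sigma)$.

**THEOREM 1.4.** *For each $\beta>\beta_c$ there is $c>0$ such that, almost surely on $\{|K|=\infty\}$,*

$$\liminf_{t\to\infty}\,t^{-1/\Delta}\log|B(o,t)|\ge c.$$

The exponent $1/\Delta$ is attained on $\mathbb Z^d$ [8, 20].

**COROLLARY 1.5.** *Suppose that $V$ carries a $\Gamma$-invariant metric $\operatorname{dist}$ whose balls of radius $r\ge1$ have $\asymp r^d$ sites. Suppose that $J(x,y)\asymp\operatorname{dist}(x,y)^{-s}$ for $x\ne y$, where $d<s<2d$, and take $\sigma=s/d$. For each $\beta>\beta_c$ there is $C<\infty$ such that, as $\operatorname{dist}(o,x)\to\infty$,*

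$$\mathbb P_\beta\Big(|K_o|=|K_x|=\infty,\ D(o,x)>C\big(\log\operatorname{dist}(o,x)\big)^\Delta\Big)\to0.$$

### 1.3. *Discussion.*

Hypothesis (1.2) comes from Hutchcroft [12], who proved under it that $\delta\le(1+\sigma)/(2-\sigma)$. Theorem 1.1 gives the optimal exponent in that theorem.

On $\mathbb Z^d$, Hutchcroft [14] proved (1.3) for boxes and obtained $\delta\le2d/(d-\alpha)$. Bäumler and Berger [5] gave lower bounds on $\delta$. The volume tail was determined for the hierarchical lattice in [15]. For smooth radial kernels on $\mathbb Z^d$, the series [17] establishes (1.1) when $\alpha\le d/3$ or $\alpha<1$. Its results for $\alpha\ge1$ below the upper critical dimension are conditional on a correlation-length hypothesis. The triangle condition on $\mathbb Z^d$ was proved without a small parameter in [16], for $\alpha<\min\{1,d/3\}$.

To our knowledge, Theorem 1.1 is therefore new even on $\mathbb Z^d$ when $\alpha\ge1$ and $d/3<\alpha<d$. Part (b) of Theorem 1.3 then shows that Sak's two-point estimate implies the predicted volume tail. Part (a) gives a short proof of the volume tail in [17] for $d/3<\alpha<1$, assuming only $J\asymp|x-y|^{-d-\alpha}$.

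Several ingredients are borrowed.

- Varying a cutoff in the kernel, and contradicting mean-field behavior in low dimensions, is the strategy of [15, 17], where it is carried out through cluster moments.
- The Burgers-type inequality for the magnetization goes back to Aizenman and Barsky [1].
- The differential inequality in Section 4.2 is that of Aizenman and Newman [2].
- Lemma 3.2 is from [12], and the use of isoperimetry in Theorem 1.3 follows [5].

The main new steps are the two-sided estimate in Lemma 3.4 and the maximum principle in Section 4.1.

We do not prove the lower bound in (1.1) for $\alpha\ge1$ below the upper critical dimension. It is expected to fail beyond the short-range crossover. Our logarithm at $\sigma=4/3$ is presumably not optimal, as the models solved in [15, 17] have $(\log n)^{1/4}$. The restriction $\sigma<2$ is necessary, since the transition can be discontinuous at $\sigma=2$ [3].

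### 1.4. *Relation to "small-world" phenomena.*

The underlying space of a network is often unknown. Theorem 1.4 shows that, among homogeneous models, the small-world growth found in [7] does not depend on that space. Its proof uses Biskup's binary hierarchy, with a mass-transport estimate in place of Euclidean boxes.

On $\mathbb Z^d$ with all nearest-neighbor bonds present, Corollary 1.5 is due to Biskup and Lin [9]. Other aspects of the supercritical phase on graphs of polynomial growth are studied in [18].

## 2. Main ideas of the proofs.

This section is an informal guide, and the later proofs do not rely on it.

### 2.1. *The critical cluster.*

By (1.2), we can remove from $\beta J$ a layer of mass $u$ that is spread over at least $cu^{-1/(\sigma-1)}$ sites. If the two ends of a bond in this layer are rarely connected, restoring the layer glues clusters together as in a branching process. The magnetization $\widetilde M$ of the reduced model then satisfies

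$$M(h)\approx\widetilde M\big(h+uM(h)\big).$$

Whatever the reduced model is, $\widetilde M(w)/w$ is convex. When $uM\gg h$, this forces $h/M$ to be nearly a *concave* function of $M$.

Now take $\beta<\beta_c$, and let $A$ be the best constant in $M(h)\le Ah^{1/\delta}$. Then $h/M\ge A^{-\delta}M^{\delta-1}$, with equality at some point. For $\delta>2$ the right side is strictly *convex*, so a concave function cannot touch it from above. Hence the branching approximation must fail at that point. For $\delta\ge\sigma/(2-\sigma)$, however, its error is bounded by a negative power of $A$. This bounds $A$ uniformly in $\beta$.

### 2.2. *The chemical distance.*

A ball with $n$ sites emits about $un$ bonds of the layer, and each leads to a new ball of the same radius. These balls stay nearly disjoint until their total size approaches the spread of the layer. Equating $un^2$ with $u^{-1/(\sigma-1)}$ shows that doubling the radius raises the volume from $n$ to about $n^{2/\sigma}$.

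## 3. Preparations.

Put $\omega=1/(\sigma-1)>1$. Constants $c,C$ may change from line to line.

### 3.1. *Known results.*

We use the BK inequality and the tree-graph inequality [2],

$$\mathbb P(x,y\in K)\le\sum_z\tau(o,z)\tau(z,x)\tau(z,y).$$

We also use the following facts.

**(P1)** We have $0<\beta_c<\infty$ [12], and $\chi_\beta<\infty$ for $\beta<\beta_c$ [1, 10].

**(P2)** [10] For finite $\Lambda$ and $x\in\Lambda$, we have $\beta_c\sum_{y\in\Lambda}\tau_{\beta_c}(x,y)J(y,\Lambda^c)\ge1$.

**(P3)** [12, Section 2] For finite nonempty $\Lambda$, let $L$ be the least integer with $\mathbb P_\beta(\max_x|K_x\cap\Lambda|\ge L)\le1/e$. There are universal $c,C>0$ such that, for all $x$ and $a\ge1$,

$$\mathbb P_\beta(|K_x\cap\Lambda|\ge aL)\le Ce^{-ca}\,\mathbb P_\beta(|K_x\cap\Lambda|\ge L).$$

**(P4)** The triangle condition (1.4) implies $\mathbb P_{\beta_c}(|K|\ge n)\le Cn^{-1/2}$. This is due to [4]; see [13] for unimodular transitive weighted graphs.

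The quantities $\tau_\beta(x,y)$ and $M_\beta(h)$ are nondecreasing and left-continuous in $\beta$. Upper bounds that are uniform for $\beta\in[\beta_c/2,\beta_c)$ therefore hold for all $\beta\le\beta_c$.

### 3.2. *Layers and two-point sums.*

**LEMMA 3.1.** *For each $b>0$ there are $a,C>0$ and $j_0\ge0$ with the following property. For $j\ge j_0$, let $\mu_j(x,\cdot)$ be the uniform probability measure on $\{y:J(x,y)\ge a2^{-j\sigma\omega}\}$. Then the $\mu_j$ are kernels and*

$$\sum_{j\ge j_0}2^{-j}\mu_j\le bJ,\qquad\|\mu_j\|\le C2^{-j\omega}.$$

PROOF. Put $\varepsilon_j=a2^{-j\sigma\omega}$. Once $j$ is large enough for (1.2) to apply, $\|\mu_j\|\le c_0^{-1}a^{1/\sigma}2^{-j\omega}$. Since $1+\omega=\sigma\omega$,

$$2^{-j}\mu_j\le c_0^{-1}a^{1/\sigma-1}\varepsilon_j\mathbf 1_{\{J\ge\varepsilon_j\}}.$$

Moreover $\sum_j\varepsilon_j\mathbf 1_{\{J\ge\varepsilon_j\}}\le2J$. Choose first $a$ and then $j_0$ large. $\square$

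For $0<u\le2^{-j_0}$, write $\mu^{(u)}=\mu_j$, where $2^{-j-1}<u\le2^{-j}$. Then

$$u\mu^{(u)}\le bJ,\qquad\|\mu^{(u)}\|\le Cu^\omega.\tag{3.1}$$

We next record Hutchcroft's hyperscaling inequality [12] in the form that we need.

**LEMMA 3.2.** *Suppose that $\delta\ge2$ and $\mathbb P_\beta(|K|\ge r)\le Hr^{-1/\delta}$ for all $r>0$. Let $\Lambda$ be finite and nonempty, and put $\ell=(H|\Lambda|)^{\delta/(\delta+1)}$. Then, with a universal constant $C$,*

$$\sum_{y\in\Lambda}\tau_\beta(x,y)\le C\,\mathbb E_\beta[|K|\wedge\ell]\le2C\,H^{2\delta/(\delta+1)}|\Lambda|^{(\delta-1)/(\delta+1)},\qquad x\in V.$$

PROOF. Take $L\ge2$ from (P3). With probability more than $1/e$, at least $L-1$ sites of $\Lambda$ lie in clusters of size at least $L-1$. Thus $(L-1)/e\le|\Lambda|H(L-1)^{-1/\delta}$, and so $L\le2e\ell$. Integrating the bound in (P3) gives

$$\mathbb E_\beta|K_x\cap\Lambda|\le\mathbb E_\beta[|K|\wedge L]+CL\,\mathbb P_\beta(|K|\ge L)\le C'\,\mathbb E_\beta[|K|\wedge\ell].$$

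Finally, $\mathbb E_\beta[|K|\wedge\ell]\le\int_0^\ell Hr^{-1/\delta}\,dr\le2H\ell^{1-1/\delta}$. $\square$

### 3.3. *Removing a layer.*

In this subsection $\lambda$ and $\mu$ are kernels with $\chi_\lambda<\infty$, $|\mu|=1$ and $u\mu\le\lambda$. For $v\in[0,u]$, write $\mathbb E_v$ for $\mathbb E_{\lambda-v\mu}$.

**LEMMA 3.3.** *If $\varphi:\mathbb N\to\mathbb R$ is Lipschitz, then $v\mapsto\mathbb E_v\varphi(|K|)$ is absolutely continuous, and for almost every $v$,*

$$-\frac d{dv}\mathbb E_v\varphi(|K|)=\sum_y\mu(o,y)\,\mathbb E_v\Big[|K|\,\mathbf 1_{\{y\notin K\}}\big(\varphi(|K|+|K_y|)-\varphi(|K|)\big)\Big].$$

PROOF. First restrict the model to a finite set $W\ni o$. By Russo's formula, minus the derivative equals

$$\sum_{x,y}\mu(x,y)\,\mathbb E_v\Big[\mathbf 1_{\{x\in K,\,y\notin K\}}\big(\varphi(|K|+|K_y|)-\varphi(|K|)\big)\Big],$$

with sites and clusters taken in $W$. Conditioning on $K$ bounds each term in absolute value by $C\mu(x,y)\tau_\lambda(o,x)\chi_\lambda$, which is summable. Integrate in $v$ and let $W\uparrow V$, using dominated convergence. Then exchange the roles of $o$ and $x$ by mass transport. $\square$

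**LEMMA 3.4.** *Let $\bar\tau=\sum_y\mu(o,y)\tau_\lambda(o,y)$. For every $h>0$,*

$$0\le M_{\lambda-u\mu}\big(h+uM_\lambda(h)\big)-M_\lambda(h)\le\frac{u\bar\tau}h.$$

PROOF. Write $M(v,h)=M_{\lambda-v\mu}(h)$ and

$$g_y=\mathbb E_v\big[\mathbf 1_{\{y\notin K\}}(1-e^{-h|K_y|})\,\big|\,K\big].$$

Apply Lemma 3.3 with $\varphi(n)=1-e^{-hn}$ to get

$$-\partial_vM=\sum_y\mu(o,y)\,\mathbb E_v\big[|K|e^{-h|K|}g_y\big],\qquad\partial_hM=\mathbb E_v\big[|K|e^{-h|K|}\big].$$

In the monotone coupling, $K$ and $K_y$ are almost surely constant for $v$ near any given value. Both derivatives are therefore continuous by bounded convergence, and $M$ is $C^1$.

Given $K$, the cluster of a site $y\notin K$ is a percolation cluster in $V\setminus K$. Hence $g_y\le M(v,h)$. On the other hand,

$$\mathbb E_v[M(v,h)-g_y]=\mathbb E_v\big[\mathbf 1_{\{y\in K\}}(1-e^{-h|K_y|})\big]\le\tau_\lambda(o,y).$$

Since $|K|e^{-h|K|}\le1/h$, we conclude that

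$$\partial_vM=-M\,\partial_hM+R,\qquad0\le R(v,h)\le\bar\tau/h.$$

Now fix $h$, put $m=M(0,h)$, and let $\psi(v)=M(v,h+vm)-m$. Then $\psi(0)=0$ and $\psi'=-\psi\,\partial_hM+R$, with $\partial_hM$ and $R$ evaluated at $(v,h+vm)$. As $\partial_hM\ge0$, solving this linear equation gives $0\le\psi(u)\le u\bar\tau/h$. $\square$

## 4. Proofs of the critical estimates.

Throughout this section we use Lemma 3.1 with $b=\beta_c/2$.

### 4.1. *Upper bound.*

**PROPOSITION 4.1.** *Let $\delta>2$ and $\delta\ge\sigma/(2-\sigma)$. There is $A_\delta<\infty$ such that*

$$M_\beta(h)\le A_\delta h^{1/\delta},\qquad h>0,\ \beta\le\beta_c.$$

*If $\sigma=4/3$, then $A_\delta\le C(\delta-2)^{-2}$ for $\delta\in(2,2.1]$.*

PROOF. Fix $\beta\in[\beta_c/2,\beta_c)$. Constants $C$ in this proof depend on neither $\beta$ nor $\delta$. Since $M_\beta(h)\le\min\{1,\chi_\beta h\}$, the function $M_\beta(h)h^{-1/\delta}$ attains its maximum $A$ at some $h_*>0$. Put $m=M_\beta(h_*)=Ah_*^{1/\delta}<1$. Define

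$$q=2^{1/\delta},\qquad\kappa=\frac{(q-1)(2-q)(2-q^2)}{2q^2},\qquad\rho=\frac\kappa{42}.$$

The assumption $\delta>2$ gives $0<\rho<1$. Finally, let

$$u=\frac{h_*}{\rho m}=\frac{m^{\delta-1}}{\rho A^\delta}.$$

If $u>2^{-j_0}$, then $A^\delta\le2^{j_0}/\rho$, which is a bound of the required form. We may thus assume $u\le2^{-j_0}$. Let $\mu=\mu^{(u)}$ and $\bar\tau=\sum_y\mu(o,y)\tau_\beta(o,y)$. We will bound $\bar\tau$ from both sides.

*Step 1: $\bar\tau/m^2$ is small if $A$ is large.* For every $r>0$,

$$\mathbb P_\beta(|K|\ge r)\le\frac{M_\beta(1/r)}{1-e^{-1}}\le2Ar^{-1/\delta}.\tag{4.1}$$

The assumption $\delta\ge\sigma/(2-\sigma)$ is equivalent to $\omega\ge(\delta+1)/(\delta-1)$. Apply Lemma 3.2 to the support of $\mu(o,\cdot)$, and use (3.1) and $u\le1$. This gives

$$\bar\tau\le CA^{\frac{2\delta}{\delta+1}}\|\mu\|^{\frac2{\delta+1}}\le CA^{\frac{2\delta}{\delta+1}}u^{\frac2{\delta-1}}=Cm^2\rho^{-\frac2{\delta-1}}A^{-\frac{4\delta}{\delta^2-1}}.\tag{4.2}$$

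*Step 2: approximate concavity.* Let $(x_1,x_2,x_3)=(\frac12,1,2)$, and put

$$z_i=\frac{M_\beta(x_ih_*)}m,\qquad w_i=z_i+\rho x_i.$$

The function $M_\beta$ is increasing and concave, and $h_*$ is a maximizer. Hence

$$\tfrac12\le z_1\le\tfrac1q,\qquad z_2=1,\qquad1\le z_3\le q.\tag{4.3}$$

Let $F(w)=m^{-1}M_{\beta J-u\mu}(umw)$. Our choice of $u$ gives $umw_i=x_ih_*+uM_\beta(x_ih_*)$. By Lemma 3.4,

$$F(w_i)=z_i+e_i,\qquad0\le e_i\le\frac{2\bar\tau}{\rho m^2}.$$

For each $k>0$, the function $(1-e^{-kw})/w=\int_0^ke^{-rw}\,dr$ is convex in $w$. Thus $F(w)/w$ is convex, and

$$Y(w)=\frac1\rho\Big(1-\frac{F(w)}w\Big)$$

is concave. Put $Y_i=Y(w_i)=(x_i-e_i/\rho)/w_i$. Since $w_1<w_2<w_3$, concavity gives

$$(w_2-w_1)(Y_3-Y_2)+(w_3-w_2)(Y_1-Y_2)\le0.\tag{4.4}$$

Set $E=\rho+\bar\tau/(\rho m)^2$. By (4.3), $w_i\ge z_i\ge\frac12$ and $x_i/z_i\le2$. Therefore

$$\Big|Y_i-\frac{x_i}{z_i}\Big|\le\rho\Big(\frac{x_i}{z_i}\Big)^2+\frac{2e_i}\rho\le4E.$$

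As $w_3-w_1\le5/2$, replacing each $Y_i$ by $x_i/z_i$ changes the left side of (4.4) by at most $20E$. Replacing each $w_i$ by $z_i$ then changes it by at most $\rho$. We obtain

$$S:=(1-z_1)\Big(\frac2{z_3}-1\Big)-(z_3-1)\Big(1-\frac1{2z_1}\Big)\le21E.\tag{4.5}$$

*Step 3: $\bar\tau/m^2$ is not small.* On the rectangle (4.3), all four factors in $S$ are nonnegative. The first product is nonincreasing in $z_1$ and in $z_3$, and the second is nondecreasing in both. Consequently,

$$S\ge\Big(1-\frac1q\Big)\Big(\frac2q-1\Big)-(q-1)\Big(1-\frac q2\Big)=\kappa.$$

By (4.5), $E\ge2\rho$, that is, $\bar\tau\ge\rho^3m^2$. Comparison with (4.2) yields

$$A\le C^{(\delta^2-1)/(4\delta)}\,\rho^{-(3\delta-1)(\delta+1)/(4\delta)}.$$

This bound does not depend on $\beta$. For $\delta\in(2,2.1]$ we have $\rho\ge c(\delta-2)$ and $(3\delta-1)(\delta+1)/(4\delta)\le2$, which gives the last assertion. $\square$

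PROOF OF THEOREMS 1.1 AND 1.2 FOR $\sigma\ge4/3$. As in (4.1), Proposition 4.1 gives $\mathbb P_{\beta_c}(|K|\ge r)\le2A_\delta r^{-1/\delta}$ for all $r>0$.

If $\sigma>4/3$, take $\delta=\sigma/(2-\sigma)$. This proves the volume bound. Lemma 3.2 then gives (1.3), because $(\delta-1)/(\delta+1)=\sigma-1$.

If $\sigma=4/3$ and $n$ is large, take $\delta=2+1/\log n$. Then $n^{-1/\delta}\le e^{1/4}n^{-1/2}$ and $A_\delta\le C(\log n)^2$. $\square$

### 4.2. *The triangle condition.*

PROOF OF THEOREMS 1.1 AND 1.2 FOR $\sigma<4/3$. Now $\omega>3$. Fix $\beta\in[\beta_c/2,\beta_c)$. All constants below are independent of $\beta$.

We remove the layers continuously, lightest first. For $j\ge j_0$ and $v\in(2^{-j},2^{1-j}]$, put $\nu_v=\mu_j$. Let $\chi(v)$ and $\tau$ be the susceptibility and two-point matrix of the kernel $\beta J-\int_0^v\nu_w\,dw$. Then $\chi$ is continuous at $0$ by monotone convergence. By Lemma 3.3, it is locally absolutely continuous for $v>0$, with

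$$-\chi'(v)=\sum_y\nu_v(o,y)\,\mathbb E\big[|K|\,\mathbf 1_{\{y\notin K\}}|K_y|\big].$$

By the BK inequality, deleting a fixed set $U$ of sites lowers the expected size of $K_y$ by at most $\chi\sum_{a\in U}\tau(a,y)$. The tree-graph inequality gives $\mathbb E[|K|\mathbf 1_{\{a\in K\}}]\le\chi\,\tau^2(o,a)$, where powers are matrix powers. Conditioning on $K$, we get

$$\mathbb E\big[|K|\,\mathbf 1_{\{y\notin K\}}|K_y|\big]\ge\chi^2\big(1-\tau^3(o,y)\big).$$

Since $\sum_y\nu_v(o,y)\tau^3(o,y)\le\|\nu_v\|\chi^3$, it follows that

$$(1/\chi)'\ge1-C_1v^\omega\chi^3.$$

Choose $v_1\in(0,2^{1-j_0}]$ with $8C_1v_1^{\omega-3}\le\frac12$. We claim that $1/\chi(v)>v/2$ on $[0,v_1]$. This holds at $0$ by (P1). If it first failed at $v$, then $(1/\chi)'\ge\frac12$ almost everywhere on $(0,v)$. That would give $1/\chi(v)\ge1/\chi(0)+v/2$, a contradiction.

Let $\tau_j$ be the two-point matrix of $\beta J-\sum_{i\ge j}2^{-i}\mu_i$, which corresponds to $v=2^{1-j}$. By the claim, there is $j_1$ such that the row sums of $\tau_j$ are at most $2^j$ for all $j\ge j_1$. Put $T_{j_1-1}=\tau_{j_1}$, and $T_j=\tau_{j+1}-\tau_j$ for $j\ge j_1$. Then $\tau_\beta=\sum_jT_j$.

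For $j\ge j_1$, a connection counted by $T_j$ must use a bond of layer $j$. The BK inequality gives $T_j\le2^{-j}\tau_{j+1}\mu_j\tau_{j+1}$ entrywise. Hence, for all $j\ge j_1-1$,

$$\sum_yT_j(x,y)\le C2^j,\qquad T_j(x,y)\le C2^j2^{-\omega j}.\tag{4.6}$$

In $(T_iT_jT_k)(o,o)$, apply the second bound to a factor of largest index and the first bound to the other two. The matrices are symmetric, so

$$\tau_\beta^3(o,o)\le C\sum_{i,j,k}2^{i+j+k}2^{-\omega\max\{i,j,k\}}\le C\sum_k2^{(3-\omega)k}<\infty.$$

By (4.6) we also have

$$\sum_{y\in\Lambda}\tau_\beta(o,y)\le C\sum_j2^j\min\{1,|\Lambda|2^{-\omega j}\}\le C|\Lambda|^{1/\omega}.$$

Letting $\beta\uparrow\beta_c$ proves (1.3) and (1.4). The volume bound follows from (P4). $\square$

### 4.3. *Lower bound.*

PROOF OF THEOREM 1.3. Summing (P2) over $x\in\Lambda$ gives

$$|\Lambda|\le\beta_c\,J(\Lambda,\Lambda^c)\max_{y\in\Lambda}\sum_{x\in\Lambda}\tau_{\beta_c}(x,y).$$

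So (a) implies (b) with another constant, and we may assume (b).

Let $\delta=\sigma/(2-\sigma)$ and $H=2A_\delta$, and take $\ell$ from Lemma 3.2. Then $|\Lambda|^{\sigma-1}\asymp\ell^{1-1/\delta}$. For $\varepsilon\in(0,1)$, that lemma and (b) give

$$c\,\ell^{1-1/\delta}\le\mathbb E_{\beta_c}[|K|\wedge\ell]\le2H(\varepsilon\ell)^{1-1/\delta}+\ell\,\mathbb P_{\beta_c}(|K|\ge\varepsilon\ell).$$

For a small fixed $\varepsilon$, we get $\mathbb P_{\beta_c}(|K|\ge\varepsilon\ell)\ge\frac c2\ell^{-1/\delta}$. Given $n$, choose $\Lambda$ so that $n\le\varepsilon\ell\le C'n$. This proves the lower bound, and Theorem 1.1 gives the upper bound. $\square$

## 5. Proofs of the chemical distance estimates.

Let $G_\beta$ denote the random graphs in their monotone coupling. To *sprinkle* a kernel $u\mu$, we add independent Poisson arrows $x\to y$ with means $u\mu(x,y)/2$ and then forget their directions.

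### 5.1. *Superpolynomial growth.*

Call a random set $\mathcal A\subset V$ a *factor* if it is a $\Gamma$-equivariant measurable function of countably many independent bond configurations. Its *density* is $\mathbb P(o\in\mathcal A)$.

**LEMMA 5.1.** *Let $\mathcal A$ be a factor of density $\theta$. Along any sequence of kernels with $|\mu|=1$ and $\|\mu\|\to0$, we have $\mu(o,\mathcal A)\to\theta$ in probability.*

PROOF. Approximate $\mathbf 1_{\{o\in\mathcal A\}}$ in $L^1$ by an indicator depending only on the bonds inside a finite set. For some $\varepsilon$ and $r$, this set lies in the $r$-ball about $o$ in the locally finite graph $\{J\ge\varepsilon\}$. Translate the approximation to each site. Translates at distance more than $2r$ in this graph are independent, so their $\mu(o,\cdot)$-average has variance $O(\|\mu\|)$. $\square$

Fix $\beta_0>\beta_c$. Let $\mathcal A$ be the union of the infinite clusters of $G_{\beta_0}$, and let $\theta>0$ be its density.

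**LEMMA 5.2.** *For all $\beta>\beta_0$ and $a>0$,*

$$\lim_{n\to\infty}\mathbb P\big(o\in\mathcal A,\ |B_{G_\beta}(o,n^a)|<n\big)=0.\tag{5.1}$$

PROOF. Clearly (5.1) holds for $(\beta,a)=(\beta_0,1)$. Choose $\eta>0$ with $(1-2\eta)\omega>1+\eta$. We show that (5.1) for $(\beta,a)$ implies it for all $\beta'>\beta$ and $a'>a/(1+\eta)$. Finitely many such steps prove the lemma.

Put $t=n^a$, $u=n^{2\eta-1}$ and $\mu=\mu^{(u)}$, using Lemma 3.1 with $b=\beta'-\beta$. Balls without a subscript are taken in $G_\beta$. Let

$$\mathcal A_n=\{x\in\mathcal A:|B(x,t)|\ge n\},\qquad\mathcal B=\{x:\mu(x,\mathcal A_n)<\theta/2\}.$$

The density of $\mathcal A\setminus\mathcal A_n$ tends to zero by assumption. By Lemma 5.1 and Markov's inequality, so does the density of $\mathcal B$.

Let $\mathcal X$ be the set of $x\in\mathcal A_n\setminus\mathcal B$ with $|B(x,2t)\setminus\mathcal B|<n/2$. Let each $x\in\mathcal X$ spread unit mass uniformly over $B(x,t)\cap\mathcal B$, which has at least $n/2$ sites. If $y$ receives mass from $x$, then all senders to $y$ lie in $B(x,2t)\setminus\mathcal B$. So $y$ receives mass at most $1$. By mass transport, the density of $\mathcal X$ is at most that of $\mathcal B$.

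We may therefore condition on the coupling up to $\beta$ and assume that $S=B(o,2t)\setminus\mathcal B$ has at least $n/2$ sites. Sprinkle $u\mu$ in $k=\lceil n^\eta\rceil$ equal independent rounds. In round $i$, look for an arrow from $S$ to a site

$$z_i\in\mathcal A_n\setminus W_i,\qquad W_i=\bigcup_{l<i}B(z_l,2t).$$

Stop if $|W_i|\ge n^{1+\eta}$. Otherwise $|W_i|\,\|\mu\|\le\theta/4$ for large $n$, and the number of suitable arrows has mean at least $\theta un/(16k)$. Hence the probability that some round fails is at most $k\exp\{-\theta un/(16k)\}$, which tends to zero.

If all $k$ rounds are completed, the balls $B(z_i,t)$ are disjoint and contain at least $n^{1+\eta}$ sites in total. Whether we stop early or not, $|B_{G_{\beta'}}(o,4t+1)|\ge n^{1+\eta}$. $\square$

### 5.2. *Doubling the radius.*

Fix a kernel $\lambda$ and positive integers $t,n$, and put $p=\mathbb P_\lambda(|B(o,t)|\ge n)$. Write $B^U(z,t)$ for the ball after the sites of $U$ are deleted. It is empty if $z\in U$.

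**LEMMA 5.3.** *Let $U$ be finite, and let $\nu$ be a probability measure on $V$ with $\nu(z)\le1/Q$ for all $z$. Then*

$$\sum_z\nu(z)\,\mathbb P_\lambda\big(|B^U(z,t)|\ge n/2\big)\ge p\Big(1-\frac{2(t+1)|U|}Q\Big).$$

PROOF. If $|B(z,t)|\ge n$, choose $w$ uniformly in $B(z,t)$, and then a uniform geodesic from $z$ to $w$. Let $F(z,a)$ be the probability, given the graph, that this geodesic visits $a$. If $|B(z,t)|<n$, put $F(z,a)=0$. The geodesic has at most $t+1$ sites, so mass transport gives

$$\sum_z\mathbb EF(z,a)\le(t+1)p,\qquad a\in V.$$

Suppose $|B(z,t)|\ge n$ but $|B^U(z,t)|<n/2$. Then, for at least half of the sites $w\in B(z,t)$, every geodesic from $z$ to $w$ meets $U$. Thus $\sum_{a\in U}F(z,a)\ge\frac12$. By Markov's inequality, the $\nu$-average of the probability of this event is at most $2|U|(t+1)p/Q$. $\square$

**LEMMA 5.4.** *Let $G$ have law $\mathbb P_\lambda$, and obtain $G'$ by sprinkling $u\mu$, where $|\mu|=1$. If*

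$$0<n'\le\min\Big\{\frac{pun^2}{16},\ \frac1{4(t+1)\|\mu\|}\Big\},$$

*then*

$$\mathbb P\big(|B_G(o,t)|\ge n,\ |B_{G'}(o,2t+1)|<n'\big)\le\frac{16}{un}.$$

PROOF. Explore $G$ breadth-first from $o$ to depth $t$, stopping when a set $S$ of $n$ sites has been found. This happens with probability $p$. Condition on such an exploration. The number of arrows leaving sites of $S$ is Poisson with mean $un/2$. Their heads $z_1,z_2,\dots$ are independent, with a common law bounded by $\|\mu\|$.

Start with $U=S$. At trial $i$, explore $G$ breadth-first from $z_i$ in $V\setminus U$ to depth $t$, and add the sites found to $U$. Every pair examined has an endpoint in the resulting set $U$. Hence the bonds inside $V\setminus U$ retain their original law. Also, $U\subset B_{G'}(o,2t+1)$ at all times.

Call a trial successful if it finds at least $n/2$ sites, or if $|U|\ge n'$ already. By Lemma 5.3, each trial succeeds with conditional probability at least $p/2$. The number of successes therefore dominates a Poisson variable with mean $pun/4$.

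By Chebyshev's inequality, there are at least $pun/8\ge2n'/n$ successes, except with probability at most $16/(pun)$. That many successes force $|U|\ge n'$. Multiplying by $p$ proves the lemma. $\square$

### 5.3. *Proofs of Theorem 1.4 and Corollary 1.5.*

PROOF OF THEOREM 1.4. Choose $\beta_c<\beta_0<\beta_1<\beta_2<\beta$, and let $\theta$ be as in Section 5.1. Use Lemma 3.1 with $b=\beta_2-\beta_1$. Put $g=2/\sigma$, and note that $(2-g)\omega=g$. Pick $\varepsilon>0$ with $(1-\varepsilon)g>1$, and let $a=\varepsilon(g-1)/2$.

Take a large integer $n_0$, and let $t_0=\lfloor n_0^a\rfloor$. By Lemma 5.2, $\mathbb P_{\beta_1}(|B(o,t_0)|\ge n_0)>\theta/2$. The same holds for $\lambda_0=\beta_1J\mathbf 1_{\{J\ge\zeta\}}$ if $\zeta>0$ is small. With a small constant $c_1\in(0,1)$ that does not depend on $n_0$, define

$$t_{k+1}=2t_k+1,\qquad n_{k+1}=\Big\lfloor\frac{c_1n_k^g}{t_k+1}\Big\rfloor.$$

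For large $n_0$, induction gives

$$\log n_0\ge g^{-k}\log n_k\ge\log n_0-\sum_{i\ge0}g^{-i-1}\log\frac{2^{i+1}(t_0+1)}{c_1}\ge(1-\varepsilon)\log n_0.\tag{5.2}$$

Let $u_k=2^{-j_k}$ be the power of $2$ in $(n_k^{g-2}/2,\,n_k^{g-2}]$. By (5.2), for large $n_0$ the indices $j_k$ are distinct and lie in the range of Lemma 3.1. We can also arrange that $\sum_k16/(u_kn_k)\le\theta/4$. Moreover, $\|\mu_{j_k}\|\le Cn_k^{-g}$.

Let $G^0$ have kernel $\lambda_0$, and obtain $G^{k+1}$ from $G^k$ by sprinkling $u_k\mu_{j_k}$. All these graphs can be realized inside $G_{\beta_2}$. For small $c_1$, Lemma 5.4 applies at step $k$ with $n'=n_{k+1}$ whenever $\mathbb P(|B_{G^k}(o,t_k)|\ge n_k)\ge\theta/4$. By induction and a union bound, this holds at every step, and the factor

$$\mathcal G=\{x:|B_{G^k}(x,t_k)|\ge n_k\text{ for all }k\ge0\}$$

has density at least $\theta/4$. Since $t_k\asymp2^k$ and $\log n_k\asymp g^k=2^{k/\Delta}$, the growth bound holds at every site connected to $\mathcal G$ in $G_\beta$.

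It remains to show that every infinite cluster of $G_\beta$ meets $\mathcal G$. We follow the argument of Häggström and Peres [11]. By Lemma 5.1 applied to the $\mu_j$, almost surely $J(x,\mathcal G)>0$ for every $x$.

Let $Z$ be an infinite component of the graph that $G_\beta$ induces on $V\setminus\mathcal G$. If $J(Z,\mathcal G)<\infty$, let each site of $Z$ send mass $J(x,\mathcal G)/J(Z,\mathcal G)$ to each $x\in Z$. Each site of $Z$ would send mass $1$ and receive infinite mass, contrary to the mass-transport principle. So almost surely $J(Z,\mathcal G)=\infty$ for every such $Z$.

Given the configurations up to $\beta_2$ and this induced graph, the bonds added between $Z$ and $\mathcal G$ in passing from $\beta_2$ to $\beta$ are independent, with infinite total mean. Thus every such $Z$ is joined to $\mathcal G$. $\square$

PROOF OF COROLLARY 1.5. Keep the construction above. The kernel $\mu_{j_k}$ is supported where $J\ge cn_k^{-2}$, and $\lambda_0$ has bounded range. Hence, for $k\ge1$, all bonds of $G^k$ have length at most $R_k=Cn_{k-1}^{2/s}$. Let $r=\operatorname{dist}(o,x)$, and take the least $k\ge1$ with $R_k\ge r$. By (5.2), $t_k\le C(\log r)^\Delta$.

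Every infinite cluster meets $\mathcal G$. So the probability that $|K_o|=\infty$, but no $o'\in\mathcal G$ is within $L$ of $o$ in both $D$ and $\operatorname{dist}$, tends to zero as $L\to\infty$. The same holds at $x$, by transitivity.

Fix $L$, and consider $o',x'\in\mathcal G$ within metric distance $L$ of $o$ and $x$, respectively. The number of such pairs is bounded. If the balls $B_{G^k}(o',t_k)$ and $B_{G^k}(x',t_k)$ are disjoint, the number of bonds added between them from $\beta_2$ to $\beta$ is Poisson with mean at least

$$c\,n_k^2\,(2t_kR_k+r+2L)^{-s}\ge c_L\,t_k^{-s}\,(n_k/n_{k-1})^2.$$

By (5.2), this tends to infinity with $r$. So, with probability tending to one, $D(o',x')\le2t_k+1$ for all these pairs. Let first $r$ and then $L$ tend to infinity. $\square$
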